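\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[headings]{fullpage}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{propn}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{conj}[equation]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{discussion}[equation]{Discussion}
\newtheorem{notation}[equation]{Notation}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
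\newcommand{\cL}{\mathcal{L}}
\newcommand{\pH}{{}^p\mathcal{H}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\minus}{\smallsetminus}
\DeclareMathOperator{\etcd}{\acute{e}cd}
\DeclareMathOperator{\qccd}{qccd}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\ptop}{top}
\DeclareMathOperator{\ara}{ara}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\charact}{char}

\title[Formulas for \'etale cohomological dimension]
{Formulas for \'etale cohomological dimension and the conjecture of Lyubeznik}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the \'etale $\ell$-cohomological dimension of every open subset
of a projective space, a smooth affine variety or a flag variety, in terms of
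cohomology with constant coefficients. For $\PP^n\minus Z$ it equals $2n$
minus the \'etale depth of the cone over $Z$.

In characteristic zero we deduce Lyubeznik's conjectured inequality between
\'etale and quasi-coherent cohomological dimension for all these open sets. It
holds for each prime $\ell$, and it is an equality for all but finitely many.
In positive characteristic it fails by arbitrarily large amounts, even for
complements of smooth projective varieties.
\end{abstract}

\maketitle

\section{Introduction}

Let $U$ be a scheme of finite type over a separably closed field $\Bbbk$, and
let $\ell\neq\charact\Bbbk$ be a prime. We are concerned with the numbers
\begin{align*}
\etcd_\ell(U)&=\max\{i:\HH^i(U_{\text{\'et}},F)\neq0
 \text{ for some $\ell$-torsion sheaf }F\},\\
\qccd(U)&=\max\{i:\HH^i(U,F)\neq0\text{ for some quasi-coherent sheaf }F\},
\end{align*}
and with $\etcd(U)=\max_{\ell\neq\charact\Bbbk}\etcd_\ell(U)$. If $U$ is the
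complement, in affine or projective space, of the zero set of an ideal $I$,
then they bound the arithmetic rank of $I$ from below:
\begin{equation}\label{eq:ara}
\ara I\geqslant\qccd(U)+1,\qquad \ara I\geqslant\etcd(U)-\dim U+1.
\end{equation}
Here $\qccd(U)$ can be read off from the local cohomology of a single module,
the polynomial ring. The aim of this paper is a comparable description of
$\etcd_\ell(U)$.

Suppose that $U=X\minus Z$ has dimension $n$, so that $\etcd(U)\leqslant2n$.
G.~Lyubeznik gave criteria for vanishing in the highest degrees
\cite[Theorems~3.5 and~4.9]{Lyu93} and upper bounds in terms of the
codimension of $Z$ \cite[Theorem~8.2]{Lyu93}. For $X=\PP^n$, M.~Kummini and
U.~Walther \cite[Theorem~2.2]{KW10} proved that
$\etcd_\ell(U)\leqslant2n-3$ if $Z$ has no isolated points and
\begin{enumerate}
\item[(i)] at each non-generic point $z$, the set $Z$ is cut out by at most
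$\min\{n-2,\,n-\dim z-1\}$ equations, where $\dim z=\dim\overline{\{z\}}$;
\item[(ii)] the components of $Z$ meet pairwise, and their cones are
analytically irreducible at the vertex;
\item[(iii)] $\HH^i(U_{\text{\'et}},\ZZ/\ell)=0$ for $i\geqslant2n-2$.
\end{enumerate}

We replace this sufficient condition for one bound by an exact formula, with
no hypothesis on $Z$. It involves the (rectified) \emph{\'etale depth}, a
notion that goes back to \cite[XIII, XIV]{SGA2}, and the top degree of
cohomology with constant coefficients:
\begin{align*}
\dep_\ell Z&=\min\{i+\dim z: z\in Z,\
 \HH^i_z((\Spec\cO^{\mathrm{sh}}_{Z,z})_{\text{\'et}},\ZZ/\ell)\neq0\},\\
h_\ell(U)&=\max\{i:\HH^i(U_{\text{\'et}},\ZZ/\ell)\neq0\}.
\end{align*}
Theorem~\ref{thm:main} says that for every closed set
$\emptyset\neq Z\subsetneq\PP^n$, with affine cone $Z'$,
\begin{equation}\label{eq:intro}
\etcd_\ell(\PP^n\minus Z)
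=\max\{2n-1-\dep_\ell Z,\ h_\ell(\PP^n\minus Z)\}=2n-\dep_\ell Z',
\end{equation}
and that $\etcd_\ell(X\minus Z)=2n-1-\dep_\ell Z$ when $X$ is smooth and
affine. In particular, (ii) can be dropped, and (i) can be weakened to a
condition that is also necessary (Corollary~\ref{cor:2n-3}).
Theorem~\ref{thm:flag} gives a formula for open subsets of any flag variety
$G/P$.

\smallskip

The question of which bound in \eqref{eq:ara} is the better one led to the
following.

\begin{conj}[{Lyubeznik \cite[p.~147]{Lyu02}}]\label{conj}
$\etcd(U)\geqslant\dim U+\qccd(U)$.
\end{conj}

Some restrictions are needed. In characteristic $2$ the conjecture fails for
an open subset of $\PP^5$ \cite{KW10}; according to \cite{Var11}, Lyubeznik
also found a counterexample in positive characteristic. Over $\CC$ it fails for
Serre's non-affine Stein surface, as E.~Ambrosi observed
\cite[Example~2]{TV26}. This leaves the case relevant to \eqref{eq:ara} in
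characteristic zero, that of open subsets of $\Aff^n$ and $\PP^n$. There the
conjecture has been verified for special families, surveyed by M.~Tsakiris and
M.~Varbaro in \cite{TV26}. They include the complements of Veronese varieties
\cite{Ogu73}, of determinantal varieties, of smooth $Z\subset\PP^n$ with
$\qccd(\PP^n\minus Z)\geqslant\operatorname{codim}Z$ \cite{Var10}, and of
certain linearly general subspace arrangements \cite[Theorem~11]{TV26}.

Section~\ref{sec:conj} settles this case. By Theorem~\ref{thm:char0}, if
$\charact\Bbbk=0$ and $U$ is any open subset of a smooth affine variety or of a
flag variety, then
\[
\etcd_\ell(U)\geqslant\dim U+\qccd(U)\quad\text{for all $\ell$, with equality
for all but finitely many $\ell$.}
\]
We then decide the conjecture for central subspace arrangements in every
characteristic, and give counterexamples with $Z$ smooth in every positive
characteristic.

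The model for \eqref{eq:intro} is A.~Ogus's formula for local cohomological
dimension in terms of de~Rham depth \cite[Theorem~2.13]{Ogu73}, recast with
perverse sheaves in \cite{RSW21} and \cite{BBL23}. Those results concern the
constant sheaf. Our task is to control all torsion sheaves, and to construct
sheaves for which the resulting bound is attained.

\section{\'Etale cohomological dimension}

We begin with smooth affine varieties and $\PP^n$. The lower bound established
along the way is used again for flag varieties. At the end of the section we
evaluate the formula for subspace arrangements.

\begin{notation}
Passing to the algebraic closure of $\Bbbk$ does not change \'etale sites, so
we take $\Bbbk$ algebraically closed. Schemes are separated and of finite type
over $\Bbbk$. Put $\Lambda=\ZZ/\ell$. A \emph{sheaf} is a constructible
\'etale sheaf of $\Lambda$-modules; these suffice to compute $\etcd_\ell$. We
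write $D(X)$ for the bounded constructible derived category, $\DD$ for Verdier
duality and $\pH^i$ for perverse cohomology. The functors $f_*$, $f_!$, $f^!$
are derived, and Tate twists are ignored. Supports are taken to be closed. For
$K\in D(X)$ set
\[
\ptop K=\max_i\,(i+\dim\Supp\cH^iK),\qquad\text{with }\dim\emptyset=-\infty.
\]
\end{notation}

\subsection*{Open subschemes of smooth affine varieties and of $\PP^n$}

\begin{thm}\label{thm:main}
Let $X$ be a smooth connected variety of dimension $n$, let
$\emptyset\neq Z\subsetneq X$ be closed, and put $U=X\minus Z$.
\begin{enumerate}
\item\label{main:aff} If $X$ is affine, then $\etcd_\ell(U)=2n-1-\dep_\ell Z$.
\item\label{main:proj} If $X=\PP^n$ and $Z'\subset\Aff^{n+1}$ is the cone over
$Z$, then
\[
\etcd_\ell(U)=\max\{2n-1-\dep_\ell Z,\ h_\ell(U)\}=2n-\dep_\ell Z'.
\]
\end{enumerate}
\end{thm}

The upper bound comes from a reduction to the diagonal,
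Lemma~\ref{lem:diagonal}. The lower bound comes from
Proposition~\ref{prop:lower}, which turns a non-zero higher direct image into a
sheaf with non-zero global cohomology. We first list the results that we quote.

\begin{discussion}\label{disc}
Besides duality and proper and smooth base change, we use the following.
\begin{enumerate}
\item\label{d:perv} (Perverse $t$-structure, \cite[2.2 and 4.0]{BBD82}.) If
$K\neq0$, then $m=\ptop K$ is the largest integer with $\pH^mK\neq0$, and there
is a triangle
\begin{equation}\label{eq:trunc}
K_<\to K\to(\pH^mK)[-m]\qquad\text{with }\ptop K_<\leqslant m-1.
\end{equation}
The least $i$ with $\pH^i\Lambda_Z\neq0$ is $\dep_\ell Z$. Equivalently,
$\ptop\DD\Lambda_Z=-\dep_\ell Z$.
\item\label{d:artin} (Artin vanishing, \cite[4.1.1--4.1.4]{BBD82}.) If $f$ is
an affine morphism, then $\ptop f_*K\leqslant\ptop K$. If $V$ is an affine
scheme, then $\HH^i(V,K)=0$ for $i>\ptop K$, and $\HH^i_c(V,P)=0$ for $P$
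perverse and $i<0$. If $v$ is an affine open immersion, then $v_!$ is perverse
$t$-exact.
\item\label{d:kunneth} (K\"unneth formula, \cite[4.2.7]{BBD82}.) For any
morphism $f$ one has $(f\times\id)_*(K\boxtimes L)\cong f_*K\boxtimes L$, and
$\DD$ commutes with $\boxtimes$. Since $\Lambda$ is a field,
$\ptop(K\boxtimes L)=\ptop K+\ptop L$.
\item\label{d:generic} (Generic base change,
\cite[Th.\ finitude, 1.9]{Del77}.) If $f$ is a morphism of $S$-schemes and $K$
is constructible, then over a dense open subset of $S$ the formation of $f_*K$
commutes with every base change.
\end{enumerate}
\end{discussion}

\begin{lemma}\label{lem:equations}
If the image of a closed immersion $i:Z\to X$ is locally the zero set of $c$
functions, then $\ptop i^!K\leqslant\ptop K+c$ for all $K\in D(X)$.
\end{lemma}

\begin{proof}
The assertion is local, and by induction we may take $c=1$. The complementary
open immersion $v$ is then affine. Apply \ref{disc}\eqref{d:artin} to the
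triangle $i_*i^!K\to K\to v_*v^*K$.
\end{proof}

\begin{lemma}\label{lem:diagonal}
Let $X$ be smooth and connected of dimension $n$, let
$\emptyset\neq Z\subsetneq X$ be closed, and let $j:U\to X$ be the inclusion of
the complement. Then
\begin{enumerate}
\item\label{diag:a} $\ptop j_*\Lambda=2n-1-\dep_\ell Z$;
\item\label{diag:b} $\ptop j_*j^*K\leqslant\ptop K+\ptop j_*\Lambda-n$ for all
$K\in D(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{diag:a}: Let $i:Z\to X$ be the inclusion. As $X$ is smooth,
$i^!\Lambda=(\DD\Lambda_Z)[-2n]$, so
\begin{equation}\label{eq:ishriek}
t:=\ptop i^!\Lambda=2n-\dep_\ell Z.
\end{equation}
Looking at a generic point of $Z$ we see that $\dep_\ell Z\leqslant n-1$, so
$t>n=\ptop\Lambda_X$. The triangle $i_*i^!\Lambda\to\Lambda\to j_*\Lambda$ now
shows that $\pH^sj_*\Lambda=0$ for $s\geqslant t$, and that
$\pH^{t-1}j_*\Lambda$ maps onto $\pH^ti_*i^!\Lambda\neq0$.

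\eqref{diag:b}: Let $\Delta:X\to X\times X$ be the diagonal,
$g:U\to U\times X$ the graph of $j$, and $\pr_2:U\times X\to X$ the projection.
Since $\pr_2$ is smooth of relative dimension $n$, the K\"unneth formula gives
\[
j_*\Lambda\boxtimes K\cong(j\times\id)_*\pr_2^*K
\cong(j\times\id)_*\pr_2^!K[-2n].
\]
We have $\Delta^!(j\times\id)_*\cong j_*g^!$ by base change, and
$g^!\pr_2^!=j^!=j^*$. Hence
\[
j_*j^*K\cong\Delta^!(j_*\Lambda\boxtimes K)[2n].
\]
The diagonal is locally the zero set of $n$ functions, so
Lemma~\ref{lem:equations} yields
$\ptop j_*j^*K\leqslant(\ptop j_*\Lambda+\ptop K)+n-2n$.
\end{proof}

The next two lemmas prepare for the lower bound. The use of general translates
and generic base change is borrowed from Beilinson \cite[Lemma~3.3]{Bei87}.
Lemma~\ref{lem:kummer} is an elementary relative of the generic vanishing
theorem of Gabber and Loeser \cite{GL96}. What matters to us is that one local
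system works for every member of a family.

\begin{lemma}\label{lem:translate}
Let $f:W\to\PP^N$ be a morphism, $K\in D(W)$ and $L\in D(\PP^N)$. For general
$\gamma\in\GL_{N+1}(\Bbbk)$,
\[
f_*(K\otimes f^*\gamma^*L)\cong f_*K\otimes\gamma^*L.
\]
\end{lemma}

\begin{proof}
The map $a:\PP^N\times\GL_{N+1}\to\PP^N\times\PP^N$,
$(x,\gamma)\mapsto(x,\gamma x)$, is smooth. Its base change along $f\times\id$
is the map $b:W\times\GL_{N+1}\to W\times\PP^N$,
$(w,\gamma)\mapsto(w,\gamma f(w))$. By the K\"unneth formula and smooth base
change,
\[
(f\times\id)_*b^*(K\boxtimes L)\cong a^*(f_*K\boxtimes L).
\]
Restrict to $\PP^N\times\{\gamma\}$ and apply \ref{disc}\eqref{d:generic} with
$S=\GL_{N+1}$.
\end{proof}

\begin{lemma}\label{lem:kummer}
Let $T=\Gm^N$, let $S$ be a scheme and let $K\in D(S\times T)$. Write $K_s$ for
the restriction of $K$ to $\{s\}\times T$. There is a non-zero local system
$\cL$ on $T$ such that
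\[
\HH^i_c(T,K_s\otimes\cL)=0\qquad
\text{for all $s\in S(\Bbbk)$ and all $i>\ptop K_s$.}
\]
\end{lemma}

\begin{proof}
We use induction on $N$; for $N=0$ take $\cL=\Lambda$. Let $b$ bound the
dimensions of the stalks of the cohomology sheaves of $K$. Choose a prime
$e\neq\ell,\charact\Bbbk$ that does not divide $|\GL_b(\Lambda)|$. Let
$[e]:\Gm\to\Gm$ be the $e$th power map, and put $\cK=[e]_*\Lambda/\Lambda$.
This is a local system of rank $e-1$. Its monodromy factors through $\mu_e$,
with zero coinvariants.

We claim that $\HH^2_c(\Gm,E\otimes\cK)=0$ for every sheaf $E$ on $\Gm$ with
stalks of dimension at most $b$. Let $V\subseteq\Gm$ be a dense open set on
which $E$ is locally constant. The group in question is the space of
$\pi_1(V)$-coinvariants of a stalk of $E\otimes\cK$. The kernel $\Pi$ of the
action of $\pi_1(V)$ on the stalk of $E$ has index prime to $e$, so it maps
onto $\mu_e$. Thus the $\Pi$-coinvariants are already zero, which proves the
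claim.

Write $T=T'\times\Gm$, let $\pi:T\to T'$ be the projection, and pull $\cK$ back
from the last factor. Put $K'=(\id\times\pi)_!(K\otimes\cK)\in D(S\times T')$,
so that $K'_s=\pi_!(K_s\otimes\cK)$. Let $E$ be a cohomology sheaf of $K_s$. By
the claim, $R^a\pi_!(E\otimes\cK)=0$ for $a\geqslant2$. If
$R^1\pi_!(E\otimes\cK)$ has a non-zero stalk at $t'$, then $\Supp E$ contains
the whole fibre $\pi^{-1}(t')$. Therefore
\[
\dim\Supp R^a\pi_!(E\otimes\cK)\leqslant\dim\Supp E-a\quad\text{for all }a,
\]
and so $\ptop K'_s\leqslant\ptop K_s$. Let $\cL'$ be a local system on $T'$
that works for $K'$. By the projection formula, $\cL=\cL'\boxtimes\cK$ works
for $K$.
\end{proof}

\begin{propn}\label{prop:lower}
Let $U$ be a scheme, $Y$ a quasi-projective scheme and $q:U\times Y\to Y$ the
projection. Let $F$ be a sheaf on $U\times Y$ whose restriction $F_x$ to
$\{x\}\times Y$ has support of dimension at most $r$ for every
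$x\in U(\Bbbk)$. Then
\[
\ptop q_*F\leqslant\etcd_\ell(U)+r.
\]
In particular, $\ptop f_*\Lambda\leqslant\etcd_\ell(U)$ for every morphism
$f:U\to Y$.
\end{propn}

\begin{proof}
The last assertion is the case where $F$ is the constant sheaf on the graph of
$f$, with $r=0$. Embed $Y$ in $\PP^N$ and extend $F$ by zero. This does not
decrease $\ptop q_*F$, so we may assume that $Y=\PP^N$. Put $K=q_*F$, which we
may take to be non-zero, $m=\ptop K$ and $P=\pH^mK$.

\emph{Step 1. We may assume that $P$ has a non-zero perverse subsheaf with
finite support.} Let $Q\neq0$ be a perverse subsheaf of $P$ with
$d=\dim\Supp Q>0$. Let $i:H\to\PP^N$ be a general hyperplane and $v$ the
inclusion of its complement. The sheaf $F'=F\otimes q^*v_!\Lambda$ satisfies
the hypothesis of the proposition, and $q_*F'\cong v_!v^*K$ by
Lemma~\ref{lem:translate}. Since $v_!v^*$ is perverse $t$-exact,
$\ptop q_*F'\leqslant m$ and $\pH^mq_*F'=v_!v^*P$. The triangle
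$v_!v^*Q\to Q\to i_*i^*Q$ gives the first of the injections
\[
Q':=\pH^{-1}(i_*i^*Q)\hookrightarrow v_!v^*Q\hookrightarrow v_!v^*P.
\]
On some smooth $d$-dimensional open subset of $\Supp Q$, the complex $Q$ is a
non-zero local system placed in degree $-d$. The hyperplane $H$ meets this
subset in a non-empty smooth variety of dimension $d-1$. Hence $Q'\neq0$ and
$\dim\Supp Q'=d-1$. In particular $\ptop q_*F'=m$. Replace $(F,Q)$ by $(F',Q')$
and repeat until $d=0$.

\emph{Step 2. The choice of a twist.} Let $T\subset\PP^N$ be the standard
torus, and let $K_<$ be as in \eqref{eq:trunc}. The restrictions to $T$ of the
$\GL_{N+1}$-translates of $K_<$ and of all the $F_x$ form one constructible
family, with base $S=\GL_{N+1}\sqcup(U\times\GL_{N+1})$. Choose $\cL$ for this
family by Lemma~\ref{lem:kummer}, and let $L$ be its extension by zero to
$\PP^N$. For $\gamma\in\GL_{N+1}(\Bbbk)$ and $M\in D(\PP^N)$ put
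\[
\Phi^i(M)=\HH^i(\PP^N,M\otimes\gamma^*L)
=\HH^i_c(T,(\gamma_*M)|_T\otimes\cL).
\]
For every $\gamma$ we have
\begin{equation}\label{eq:phi}
\Phi^{m+1}(K_<)=0,\qquad\Phi^i(F_x)=0\ \text{ for $i>r$ and all $x$},\qquad
\Phi^{-1}(P/Q)=0.
\end{equation}
The first two hold by the choice of $\cL$. The third holds by
\ref{disc}\eqref{d:artin}, because $T$ is affine and tensoring with $\cL$
preserves perversity. Now fix $\gamma$ so general that
$\gamma(\Supp Q)\subset T$ and that Lemma~\ref{lem:translate} applies to $q$,
$F$ and $L$.

\emph{Step 3. Conclusion.} As $Q$ is a non-zero skyscraper sheaf and
$\cL\neq0$, we have $\Phi^0(Q)\neq0$. By \eqref{eq:phi}, the map
$\Phi^0(Q)\to\Phi^0(P)$ is injective and the map $\Phi^m(K)\to\Phi^0(P)$ is
surjective. Thus the sheaf $E=F\otimes q^*\gamma^*L$ satisfies
\[
\HH^m(U\times\PP^N,E)=\Phi^m(K)\neq0.
\]
Let $p:U\times\PP^N\to U$ be the projection. By proper base change, the stalk
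of $R^ip_*E$ at $x$ is $\Phi^i(F_x)$, so $R^ip_*E=0$ for $i>r$. The Leray
spectral sequence provides an $i\leqslant r$ with $\HH^{m-i}(U,R^ip_*E)\neq0$.
Hence $m-r\leqslant\etcd_\ell(U)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $j:U\to X$ be the inclusion and $m=\ptop j_*\Lambda$. In both cases,
Lemma~\ref{lem:diagonal}\eqref{diag:a} and Proposition~\ref{prop:lower} give
$m=2n-1-\dep_\ell Z\leqslant\etcd_\ell(U)$.

\eqref{main:aff}: Let $F$ be a sheaf on $U$. Since $\ptop j_!F\leqslant n$,
Lemma~\ref{lem:diagonal}\eqref{diag:b} shows that $\ptop j_*F\leqslant m$. By
Artin vanishing, $\HH^i(U,F)=\HH^i(X,j_*F)=0$ for $i>m$.

\eqref{main:proj}: Let $j':U'\to\Aff^{n+1}$ be the complement of $Z'$, let
$\pi:U'\to U$ be the projection, and put
$m'=\ptop j'_*\Lambda=2n+1-\dep_\ell Z'$. As $\pi$ is a $\Gm$-torsor, for each
sheaf $F$ on $U$ the sheaf $R^a\pi_*\pi^*F$ is $F$ for $a=0,1$ and is zero
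otherwise. So if the cohomology of $F$ has top degree $t$, then that of
$\pi^*F$ has top degree $t+1$. It follows that $h_\ell(U')=h_\ell(U)+1$ and,
using \eqref{main:aff}, that
\[
\max\{m,h_\ell(U)\}\leqslant\etcd_\ell(U)\leqslant\etcd_\ell(U')-1=m'-1.
\]
It remains to show that if $m'>m+1$, then $h_\ell(U')\geqslant m'$. Away from
the origin, $j'_*\Lambda$ is the pull-back of $j_*\Lambda$, so it has no
perverse cohomology there in degrees above $m+1$. Hence
$P=\pH^{m'}j'_*\Lambda$ is a non-zero skyscraper sheaf at the origin. By
\eqref{eq:trunc} and Artin vanishing, $\HH^{m'}(U',\Lambda)$ maps onto
$\HH^0(\Aff^{n+1},P)\neq0$.
\end{proof}

By Poincar\'e duality and the long exact sequence for cohomology with compact
supports, for $U=\PP^n\minus Z$ we have
\begin{equation}\label{eq:lefschetz}
h_\ell(U)\leqslant2n-1-s\iff\HH^i(\PP^n,\Lambda)\to\HH^i(Z,\Lambda)\text{ is }
\begin{cases}\text{bijective}&\text{for }i<s,\\
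\text{injective}&\text{for }i=s.\end{cases}
\end{equation}
The case $s=2$ is the one studied in \cite{KW10}.

\begin{cor}\label{cor:2n-3}
Let $\emptyset\neq Z\subsetneq\PP^n$ be a reduced closed subscheme. Then
$\etcd_\ell(\PP^n\minus Z)\leqslant2n-3$ if and only if both of the following
hold:
\begin{enumerate}
\item\label{c:local} every component of $Z$ has dimension at least $2$, and the
punctured spectrum of $\cO^{\mathrm{sh}}_{Z,z}$ is connected for every closed
point $z\in Z$;
\item\label{c:global} $Z$ is connected, and $\Pic(Z)/\langle\cO_Z(1)\rangle$
has no $\ell$-torsion.
\end{enumerate}
\end{cor}

\begin{proof}
The inequality $\dep_\ell Z\geqslant2$ means that $\HH^0_z$ vanishes when
$\dim z\leqslant1$ and that $\HH^1_z$ vanishes when $\dim z=0$. This is
\eqref{c:local}. By \eqref{eq:lefschetz}, we have
$h_\ell(\PP^n\minus Z)\leqslant2n-3$ if and only if $Z$ is connected,
$\HH^1(Z,\Lambda)=0$, and $c_1(\cO_Z(1))\neq0$ in $\HH^2(Z,\Lambda)$. By the
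Kummer sequence, the last two conditions say that $\Pic(Z)$ has no
$\ell$-torsion and that $\cO_Z(1)$ is not an $\ell$th power. Given
\eqref{c:local}, the class of $\cO_Z(1)$ has infinite order, and so the three
conditions amount to \eqref{c:global}. Now apply
Theorem~\ref{thm:main}\eqref{main:proj}.
\end{proof}

\begin{remark}
If $Z$ is locally the zero set of $c$ functions, then
$\dep_\ell Z\geqslant n-c$ by Lemma~\ref{lem:equations} and
\eqref{eq:ishriek}. Therefore
\[
\etcd_\ell(\PP^n\minus Z)\leqslant\max\{n+c-1,\ h_\ell(\PP^n\minus Z)\}.
\]
Taking $c=n-2$ recovers \cite[Theorem~2.2]{KW10}. Of the conditions listed in
the introduction, (i) is used only at closed points and (ii) is not used.
\end{remark}

\subsection*{Open subschemes of flag varieties}
For a flag variety, the role of $j_*\Lambda$ is played by a complex on the
opposite flag variety.

\begin{notation}\label{not:flag}
Let $G$ be a connected reductive group, let $P$ and $P^-$ be opposite (reduced)
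parabolic subgroups, and put $X=G/P$, $Y=G/P^-$ and $n=\dim X=\dim Y$. Write
$P_x$ for the stabilizer of a point $x$ of $X$ or $Y$. Let
$u:\Theta\to X\times Y$ be the inclusion of the open $G$-orbit; it consists of
the pairs $(x,y)$ such that $P_x$ and $P_y$ are opposite. The variety
$\Theta\cong G/(P\cap P^-)$ is affine, because $P\cap P^-$ is reductive
\cite{Ric77}. Let $p:\Theta\to X$ be the projection and $u_x:\Theta_x\to Y$ the
inclusion of its fibre over $x$, a big cell isomorphic to $\Aff^n$.

For a non-empty open subset $j:U\to X$, let $q:U\times Y\to Y$ be the
projection, and set
\[
B=q_*\bigl((u_!\Lambda)|_{U\times Y}\bigr)\in D(Y).
\]
Thus $\cH^iB$ is the sheaf associated with the presheaf of relative cohomology
groups $V\mapsto\HH^i(U\times V,(U\times V)\minus\Theta;\Lambda)$. If
$X=\PP^n$, then $Y$ is the dual projective space and $\Theta$ is the set of
non-incident pairs.
\end{notation}

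\begin{thm}\label{thm:flag}
With this notation, $\etcd_\ell(U)=\ptop B-n$. Moreover, every sheaf $F$ on $U$
satisfies $\HH^i(U,F)=0$ for $i>\dim\Supp F+\etcd_\ell(U)-n$.
\end{thm}

The next lemma takes the place of Lemma~\ref{lem:diagonal}. It is a form of the
known invertibility of the Radon transform attached to $\Theta$; see
\cite{BBM04} for full flag varieties and \cite{Yah17} for $\mathcal D$-modules
on partial ones. We prove the version that we need.

\begin{lemma}\label{lem:radon}
For all $K\in D(X)$ one has
$j_*j^*K\cong p_*\bigl((K\boxtimes B)|_\Theta\bigr)[2n]$.
\end{lemma}

\begin{proof}
Put $J=u_*\Lambda$. Since $G\to X$ has local sections, the pair
$(X\times Y,\Theta)$ is locally trivial over $X$. Hence
$J|_{\{x\}\times Y}\cong u_{x*}\Lambda$. Write points of $X\times\Theta$ as
$(x,x',y)$ with $(x',y)\in\Theta$, and define $\rho(x,x',y)=(x,x')$ and
$\sigma(x,x',y)=(x,y)$. We claim that
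\begin{equation}\label{eq:kernel}
\rho_!\sigma^*J\cong\Delta_*\Lambda[-2n]\quad\text{on }X\times X.
\end{equation}
By proper base change, the restriction of the left side to the diagonal is
$p_!\Lambda\cong\Lambda[-2n]$. So it suffices to show that its stalk
$R\Gamma_c(\Theta_{x'},u_{x*}\Lambda)$ at $(x,x')$ vanishes when $x\neq x'$. Up
to a shift, this stalk is dual to $R\Gamma(\Theta_{x'},u_{x!}\Lambda)$, the
cohomology of $\Theta_{x'}$ relative to the closed subset
$C=\Theta_{x'}\minus\Theta_x$.

Choose a maximal torus $T$ of $G$ inside $P_x\cap P_{x'}$. A parabolic subgroup
containing $T$ has exactly one opposite that contains $T$. Let
$y_0\in\Theta_{x'}$ be the point with $T\subseteq P_{y_0}$. As
$P_x\neq P_{x'}$, the group $P_x$ is not opposite to $P_{y_0}$; that is,
$y_0\in C$. Acting on $y_0$ identifies the unipotent radical of $P_{x'}$ with
$\Theta_{x'}$, $T$-equivariantly. Take a cocharacter of $T$ that is positive on
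the roots of this radical. The resulting action of $\Gm$ extends to a morphism
$\Aff^1\times\Theta_{x'}\to\Theta_{x'}$ that sends $\{0\}\times\Theta_{x'}$ to
$y_0$. It preserves $C$, since $T$ fixes $x$. By homotopy invariance, both
$\Theta_{x'}$ and $C$ have the cohomology of the point $y_0$. The relative
cohomology is therefore zero, and \eqref{eq:kernel} follows.

Put $A=q_!(J|_{U\times Y})$. Push $\sigma^*J$ forward with compact supports
along $U\times\Theta\to X$, $(x,x',y)\mapsto x'$. If we factor this map through
$\Theta$ we get $p_!((\Lambda\boxtimes A)|_\Theta)$. If we factor it through
$U\times X$ we get $j_!\Lambda[-2n]$, by \eqref{eq:kernel}. Tensoring with
$\DD K$ and using the projection formula, we obtain
\[
p_!\bigl((\DD K\boxtimes A)|_\Theta\bigr)\cong j_!j^*\DD K[-2n].
\]
Now apply $\DD$, noting that $\DD J=u_!\Lambda[4n]$ and hence $\DD A=B[4n]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flag}]
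Let $F$ be a sheaf on $U$. Lemma~\ref{lem:radon} gives
$\HH^i(U,F)\cong\HH^{i+2n}(\Theta,j_!F\boxtimes B)$. As $\Theta$ is affine,
this group vanishes for $i>\dim\Supp F+\ptop B-2n$. In particular
$\etcd_\ell(U)\leqslant\ptop B-n$. The reverse inequality is
Proposition~\ref{prop:lower} with $r=n$.
\end{proof}

\begin{example}
The first equality of Theorem~\ref{thm:main}\eqref{main:proj} does not carry
over to all flag varieties. Let $X$ be the Grassmannian of lines in $\PP^3$, so
that $n=4$, and let $Z\cong\PP^2$ be the set of lines through a point $o$.
Projection from $o$ makes $U$ an $\Aff^2$-bundle over $\PP^2$. So $h_\ell(U)=4$
and $2n-1-\dep_\ell Z=5$. The lines in a plane that misses $o$ form a
projective surface $S\subset U$, and $\HH^4(U,\Lambda_S)\neq0$. By
Theorem~\ref{thm:flag}, $\etcd_\ell(U)\geqslant6$.
\end{example}

\subsection*{Subspace arrangements}
For an arrangement, the \'etale depth is combinatorial.

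\begin{notation}\label{not:arr}
Let $Z\subset\Aff^n$ be the union of non-zero proper linear subspaces
$V_1,\dots,V_s$. For $\emptyset\neq\sigma\subseteq\{1,\dots,s\}$ put
$V_\sigma=\bigcap_{a\in\sigma}V_a$. Let $N_d$ be the simplicial complex of
those $\sigma$ with $\dim V_\sigma\geqslant d$. For a field $\mathbb F$ set
\[
\delta(\mathbb F)=\min\{d+i:\HH_i(N_d,N_{d+1};\mathbb F)\neq0\}.
\]
This number depends on $\mathbb F$ only through its characteristic.
\end{notation}

\begin{thm}\label{thm:arr}
With this notation, $\dep_\ell Z=\delta(\ZZ/\ell)$ and
$\etcd_\ell(\Aff^n\minus Z)=2n-1-\delta(\ZZ/\ell)$.
\end{thm}

\begin{proof}
The sheaf $\Lambda_Z$ is resolved by the Mayer--Vietoris complex, whose $i$th
term is $\bigoplus_{|\sigma|=i+1}\Lambda_{V_\sigma}$. List the distinct
subspaces $W$ among the $V_\sigma$ in order of increasing dimension. This
filters the complex by subcomplexes with successive quotients
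$\Lambda_W\otimes C_W$, where $C_W$ is a complex of vector spaces with basis
$\{\sigma:V_\sigma=W\}$. The sum $\bigoplus_{\dim W=d}C_W$ is the cochain
complex of the pair $(N_d,N_{d+1})$. For $\dim W=d$ we have
\[
\pH^{d+i}(\Lambda_W\otimes C_W)=\Lambda_W[d]\otimes\HH^i(C_W).
\]
The perverse sheaves $\Lambda_W[\dim W]$ are simple and pairwise
non-isomorphic. So each connecting map in the long exact perverse cohomology
sequences of the filtration goes between objects with no common composition
factor, and is zero. Thus $\pH^m\Lambda_Z\neq0$ if and only if
$\HH^{m-d}(N_d,N_{d+1};\Lambda)\neq0$ for some $d$. This proves the first
assertion. The second follows from Theorem~\ref{thm:main}\eqref{main:aff}.
\end{proof}

\section{The conjecture of Lyubeznik}\label{sec:conj}

We now compare the formulas above with $\qccd(U)$. On a locally closed
subscheme $U$ of $\PP^N$, every quasi-coherent sheaf is a quotient of a direct
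sum of sheaves $\cO_U(a)$. As cohomology in degree $\qccd(U)$ is right exact
and commutes with direct sums,
\begin{equation}\label{eq:linebundles}
\qccd(U)=\max\{i:\HH^i(U,\cO_U(a))\neq0\text{ for some }a\in\ZZ\}.
\end{equation}
In particular $\qccd(U)$ is unchanged by extension of the ground field, and we
continue to take $\Bbbk$ algebraically closed.

\subsection*{Characteristic zero}

\begin{thm}\label{thm:char0}
Suppose that $\charact\Bbbk=0$. Let $X$ be a smooth connected affine variety or
a flag variety $G/P$, of dimension $n$, and let $U\subseteq X$ be a non-empty
open subset. Then
\[
\etcd_\ell(U)\geqslant n+\qccd(U)
\]
for every prime $\ell$, and equality holds for all but finitely many $\ell$. In
particular, Conjecture~\ref{conj} is true for $U$.
\end{thm}

The point is that the formulas of the previous section compute $n+\qccd(U)$
when $\ZZ/\ell$ is replaced by $\CC$.

\begin{discussion}\label{disc:RH}
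Let $\Bbbk=\CC$, and use the classical topology. For $A=\ZZ$, $\ZZ/\ell$ or
$\CC$, define an algebraically constructible complex $E_A$ by
\[
E_A=\begin{cases}j_*A[n]&\text{if $X$ is affine},\\
q_*\bigl((u_!A)|_{U\times Y}\bigr)[2n]&\text{if }X=G/P.\end{cases}
\]
Theorems~\ref{thm:main} and~\ref{thm:flag},
Lemma~\ref{lem:diagonal}\eqref{diag:a} and the comparison theorem for direct
images \cite[XVI.4.1]{SGA4} give
\begin{equation}\label{eq:E}
\etcd_\ell(U)=n+\ptop E_{\ZZ/\ell}.
\end{equation}
(If $U=X$ is affine, this follows from Proposition~\ref{prop:lower} and Artin
vanishing.)

We use the Riemann--Hilbert correspondence
\cite[Theorems~7.1.1, 7.2.2 and~7.2.5]{HTT08}. On a smooth variety $V$, the
de~Rham functor $\DR$ is an equivalence from regular holonomic complexes of
algebraic $\mathcal D$-modules to constructible complexes. It carries the
standard $t$-structure to the perverse one, the direct image $f_+$ to $f_*$,
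and $\cO_V$ to $\CC[\dim V]$. It commutes with external products and with
restriction to open sets. If $f$ is smooth of relative dimension $n$, then
$f_+\mathcal M$ is, as a complex of $\cO$-modules, the derived direct image of
the relative de~Rham complex $(\Omega_f^\bullet\otimes\mathcal M)[n]$.
\end{discussion}

The affine case of the next lemma is Ogus's theorem, in the form given in
\cite[Theorem~1]{RSW21} and \cite[\S3.1]{BBL23}.

\begin{lemma}\label{lem:qccd}
In the situation of Discussion~\ref{disc:RH}, $\ptop E_\CC=\qccd(U)$.
\end{lemma}

\begin{proof}
Put $c=\ptop E_\CC$. If $X$ is affine, then $E_\CC=\DR(j_+\cO_U)$. So $c$ is
the largest $i$ with $R^ij_*\cO_U\neq0$, that is, with $\HH^i(U,\cO_U)\neq0$.
This is $\qccd(U)$, since we may take $\cO_U(1)$ trivial in
\eqref{eq:linebundles}.

Let $X=G/P$. As $u$ is affine, $u_!\CC[2n]$ is perverse. Let $\mathcal N$ be
the regular holonomic $\mathcal D$-module that corresponds to its restriction
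to $U\times Y$, and put $\mathcal B=q_+\mathcal N$. Then
$\DR\mathcal B=E_\CC$, so $c$ is the largest $i$ with $\cH^i\mathcal B\neq0$.

For an affine open set $V\subseteq Y$, the group $\Gamma(V,\cH^i\mathcal B)$ is
the $i$th hypercohomology, on $U\times V$, of the relative de~Rham complex of
$\mathcal N$. The terms of this complex are quasi-coherent and lie in degrees
$-n,\dots,0$. Also $\qccd(U\times V)\leqslant\qccd(U)$, because
$U\times V\to U$ is affine. Hence $c\leqslant\qccd(U)$.

For the reverse inequality, note that the proof of Lemma~\ref{lem:radon}
applies without change to coefficients $\CC$ in the classical topology. Taking
$K=\CC[n]$ gives $j_*\CC[n]\cong p_*((\CC[n]\boxtimes E_\CC)|_\Theta)$, and
therefore
\[
j_+\cO_U\cong p_+\mathcal M,\qquad\text{where }
\mathcal M=(\cO_X\boxtimes\mathcal B)|_\Theta.
\]
Represent $\mathcal M$ by a bounded complex of quasi-coherent
$\mathcal D$-modules in degrees $\leqslant c$. The morphism $p$ is smooth and
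affine. So $Rj_*\cO_U$ is isomorphic, in the derived category of
$\cO_X$-modules, to a bounded complex in degrees $\leqslant c$ whose terms have
the form $p_*\mathcal G$, with $\mathcal G$ quasi-coherent on $\Theta$. For a
line bundle $\mathcal F$ on $X$, the sheaf
$\mathcal F\otimes p_*\mathcal G=p_*(p^*\mathcal F\otimes\mathcal G)$ has no
higher cohomology, because $\Theta$ is affine. It follows that
\[
\HH^i(U,\mathcal F|_U)=\HH^i(X,\mathcal F\otimes Rj_*\cO_U)=0\quad
\text{for }i>c.
\]
By \eqref{eq:linebundles}, $\qccd(U)\leqslant c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:char0}]
The \'etale complexes $j_*\Lambda$ and $B$ are compatible with extensions of
algebraically closed fields. By Theorems~\ref{thm:main} and~\ref{thm:flag},
$\etcd_\ell(U)$ is therefore invariant under such extensions, and so is
$\qccd(U)$. The pair $(X,U)$ is defined over a countable algebraically closed
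field, so we may assume that $\Bbbk=\CC$.

The stalks of $E_A$ compute the cohomology, with coefficients in $A$, of pairs
of semialgebraic sets. Such pairs have finite homotopy type, so
$E_A\cong E_\ZZ\otimes^L A$. By constructibility, the groups $(\cH^iE_\ZZ)_y$
are finitely generated and fall into finitely many isomorphism classes. The
universal coefficient theorem gives
\[
\dim_{\ZZ/\ell}(\cH^iE_{\ZZ/\ell})_y\geqslant\dim_\CC(\cH^iE_\CC)_y
\quad\text{for all $i$ and $y$},
\]
with equality unless one of these groups has $\ell$-torsion. Hence
$\ptop E_{\ZZ/\ell}\geqslant\ptop E_\CC$, with equality for all but finitely
many $\ell$. Now combine \eqref{eq:E} with Lemma~\ref{lem:qccd}.
\end{proof}

\begin{remark}
Exceptional primes do occur, as Ogus found \cite{Ogu73}. Let $Z\subset\PP^n$ be
the $e$th Veronese embedding of $\PP^d$, with $d,e\geqslant2$.
Theorem~\ref{thm:main} and \eqref{eq:lefschetz} show that
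$\etcd_\ell(\PP^n\minus Z)$ is $2n-2$ if $\ell$ divides $e$, and is $2n-d-1$
otherwise.
\end{remark}

\subsection*{Arbitrary characteristic}
For arrangements as in Notation~\ref{not:arr}, Pascoe and Witt proved in every
characteristic that
\begin{equation}\label{eq:PW}
\qccd(\Aff^n\minus Z)=n-1-\delta(\Bbbk);
\end{equation}
see \cite[Theorem~8]{TV26}. Theorem~\ref{thm:arr} is the \'etale counterpart of
this formula.

\begin{cor}\label{cor:arr}
Let $Z\subset\Aff^n$ be as in Notation~\ref{not:arr}, and put
$U=\Aff^n\minus Z$.
\begin{enumerate}
\item\label{arr:a} Conjecture~\ref{conj} holds for $U$ if and only if
$\delta(\ZZ/\ell)\leqslant\delta(\Bbbk)$ for some prime
$\ell\neq\charact\Bbbk$.
\item\label{arr:b} Suppose that the arrangement is linearly general, that is,
$\operatorname{codim}V_\sigma=\min\{n,\sum_{a\in\sigma}\operatorname{codim}V_a\}$
for all $\sigma$. Then $\etcd_\ell(U)=n+\qccd(U)$ for all
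$\ell\neq\charact\Bbbk$.
\item\label{arr:c} Suppose that $Z$ is defined by square-free monomials, and
let $J$ be the ideal that they generate in $R'=(\ZZ/\ell)[x_1,\dots,x_n]$. Then
$\etcd_\ell(U)=n-1+\pd R'/J$.
\end{enumerate}
\end{cor}

\begin{proof}
Part \eqref{arr:a} follows from Theorem~\ref{thm:arr} and \eqref{eq:PW}. In
\eqref{arr:b}, the groups $\HH_i(N_d,N_{d+1};\ZZ)$ are free: for $d>0$ the
differentials of the relative chain complex vanish, and for $d=0$ this is
\cite[Lemma~10]{TV26}. So $\delta$ does not depend on the field. For
\eqref{arr:c}, apply \eqref{eq:PW} to the same coordinate arrangement over an
algebraic closure of $\ZZ/\ell$. It shows that $n-\delta(\ZZ/\ell)$ is the
largest $i$ with $\HH^i_J(R')\neq0$. That number is $\pd R'/J$ by
\cite[Theorem~1]{Lyu84}.
\end{proof}

Part \eqref{arr:b} removes the numerical hypothesis from
\cite[Theorem~11]{TV26} and turns its inequality into an equality. For
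Reisner's ideal, $\pd R'/J$ is $3$ if $\ell$ is odd and $4$ if $\ell=2$, so
part \eqref{arr:c} returns the values $8$ and $9$ obtained in \cite{KW10} for
the complement in $\Aff^6$.

Our last example shows that, in positive characteristic, smoothness of $Z$ does
not save the conjecture, even up to an additive constant.

\begin{example}
Let $\charact\Bbbk=p>0$ and $d\geqslant2$. By the Godeaux--Serre construction
\cite[Proposition~15]{Ser58}, there is a smooth $d$-dimensional complete
intersection $W$ in a projective space on which $\ZZ/p$ acts freely, through a
linear representation. The quotient $Z$ is smooth, and $\cO_W(1)$ descends to
an ample line bundle on $Z$. Embed $Z$ in $\PP^n$ by the $p^a$th power of this
bundle, for $a\gg0$, and put $U=\PP^n\minus Z$.

Let $\ell\neq p$. The pull-back $\HH^i(Z,\Lambda)\to\HH^i(W,\Lambda)$ is
injective. It sends the hyperplane class of $Z$ to $p^a$ times that of $W$, and
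$p^a$ is a unit in $\Lambda$. By the weak Lefschetz theorem for $W$, the map
$\HH^i(\PP^n,\Lambda)\to\HH^i(Z,\Lambda)$ is therefore bijective for $i<d$ and
injective for $i=d$. Since $\dep_\ell Z=d$, Theorem~\ref{thm:main} and
\eqref{eq:lefschetz} give $\etcd(U)=2n-d-1$.

Let $I\subset R=\Bbbk[x_0,\dots,x_n]$ be the ideal of $Z$, and let
$\mathfrak m=(x_0,\dots,x_n)$. Through the Artin--Schreier sequence, the
connected $\ZZ/p$-cover $W\to Z$ gives a non-zero Frobenius-fixed element of
$\HH^1(Z,\cO_Z)=\HH^2_{\mathfrak m}(R/I)_0$. By \cite[Theorem~1.1]{Lyu06}, the
module $\HH_I^{n+1-i}(R)_{\mathfrak m}$ vanishes if and only if Frobenius is
nilpotent on $\HH^i_{\mathfrak m}(R/I)$. Hence $\HH^{n-1}_I(R)\neq0$, so that
$\qccd(U)\geqslant n-2$. We conclude that
\[
\dim U+\qccd(U)-\etcd(U)\geqslant d-1.
\]
\end{example}

\end{document}
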